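# Subnormal operator algebras are hyperreflexive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olin and Thomson proved in 1980 that every subnormal operator is reflexive. We prove that every jointly subnormal family of operators is reflexive, with no hypothesis on its spectrum or cardinality. More strongly, the weak\*-closed algebra that it generates is hyperreflexive with distance constant at most 20, and has property $\mathbb A_1(1)$. One step of the proof resembles the graph-subspace argument used by Kribs and Power for higher rank graph algebras. Their right creation operators correspond in that step to local intertwiners obtained from a variational principle.

## 1. Introduction

Let $W\subset B(H)$ be a unital algebra, and let $\operatorname{Lat}W$ be the set of projections onto its closed invariant subspaces. For $T\in B(H)$ put
$$\beta(T)=\sup_{P\in\operatorname{Lat}W}\|(I-P)TP\|=\sup\{|\langle Tx,y\rangle|:\ \|x\|,\|y\|\le1,\ y\perp Wx\}.$$
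The algebra is *reflexive* if $\beta(T)=0$ implies $T\in W$. It is *hyperreflexive* with constant at most $C$ if $\operatorname{dist}(T,W)\le C\beta(T)$ for all $T$.

A family of operators on $H$ is *jointly subnormal* if it extends to a commuting family of normal operators on a larger Hilbert space. By Fuglede's theorem, these normal operators generate an abelian von Neumann algebra. We therefore work in the following setting.

> **Setting.** $K$ is a complex Hilbert space. $A\subset B(K)$ is a unital algebra that generates an abelian von Neumann algebra $N$. $H\subset K$ is a closed $A$-invariant subspace. $W$ is the weak\* closure of $A|_H$ in $B(H)$.

No separability is assumed.

### Previous results

*Reflexivity.* Sarason [19] proved reflexivity for weakly closed unital algebras of normal operators and of analytic Toeplitz operators. Olin and Thomson [17] proved it for a single subnormal operator. This raised the question of whether every subnormal tuple is reflexive. Yan [22] showed that such tuples have joint invariant subspaces. Reflexivity has been proved for:

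- certain subnormal tuples (McCarthy [16]);
- commuting isometries (Bercovici [2]);
- spherical isometries (Didas [8]) and isometries over suitably regular function algebras (Eschmeier [11]);
- subnormal tuples with rich spectrum or isometric $H^\infty$-calculus on the ball (Eschmeier [10]), and on strictly pseudoconvex or bounded symmetric domains (Didas and Eschmeier [9]);
- certain multiplication tuples on spaces of holomorphic functions (Chavan, Podder and Trivedi [6]).

To my knowledge, the general question has remained open even for pairs.

*Hyperreflexivity.* This is known for abelian von Neumann algebras (Rosenoer [18]), the unilateral shift (Davidson [7]) and quasinormal operators (Kliś and Ptak [13]). Fuller and Kennedy [12] obtained the constant 95 for a single isometry. Bercovici [3] obtained the constant 3 under a strong factorization hypothesis, which the unilateral shift does not satisfy. I know of no earlier result covering all single subnormal operators.

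*Factorization.* For a single subnormal operator, every weak\*-continuous functional on $W$ is a vector functional [17]. Bercovici and Conway [4] obtained the optimal norm bound.

### New results

**Theorem A.** *In the setting above,*
$$\operatorname{dist}(T,W)\le 20\,\beta(T)\qquad(T\in B(H)).$$
*In particular, $W$ is reflexive and is closed in the weak operator topology.*

**Theorem B.** *The algebra $W$ has property $\mathbb A_1(1)$. That is, for each weak\*-continuous functional $\varphi$ on $W$ and each $\varepsilon>0$, there are $x,y\in H$ with $\|x\|\|y\|\le\|\varphi\|+\varepsilon$ and $\varphi(S)=\langle Sx,y\rangle$ for all $S\in W$.*

Thus every subnormal tuple is reflexive, and every subnormal operator or tuple is hyperreflexive with a universal constant. Further consequences are in Section 7.

### Method

Kribs and Power [15, proof of Theorem 5.4] test an operator $T$ against the range of $R_x+R_\nu$, where $R_x$ is a vertex projection and $R_\nu$ is a right creation operator. This range is the graph of an intertwiner. Its invariance forces the symbols of $T$ on two cyclic subspaces to agree. Lemma 7 below is a quantitative estimate of a similar kind.

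In our setting no creation operators are available, so the intertwiners must be constructed. Section 3 constructs a vector $z$ for which all the maps $az\mapsto ax_j$ are contractive. Section 4 shows that, away from a selfadjoint summand, the cyclic subspace of $z$ can be made almost orthogonal to prescribed vectors. The use of extremal functions in $L^p$, $p>2$, together with Cauchy transforms, goes back to Brennan [5] and Thomson [21].

Besides standard functional analysis, the proofs of Theorems A and B use two published results.

**(S)** (Stegall [20].) Let $C$ be a nonempty closed bounded convex subset of a reflexive real Banach space. Let $F:C\to\mathbb R$ be upper semicontinuous and bounded above. Then there are continuous linear functionals $\ell$ of arbitrarily small norm such that $F+\ell$ attains its maximum on $C$.

**(R)** (Rosenoer [18].) Every abelian von Neumann algebra is hyperreflexive with constant at most 2.

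## 2. Notation and two lemmas

Identify $N$ with $L^\infty(\Omega,\mu)$, with predual $L^1(\mu)$. Identify projections of $N$ with measurable sets modulo null sets. For $x,y\in K$, define $[x,y]\in L^1(\mu)$ by
$$\langle gx,y\rangle=\int g\,[x,y]\,d\mu\qquad(g\in N),$$
and put $|x|=[x,x]^{1/2}$. Each finite matrix $([x_i,x_j])$ is positive semidefinite almost everywhere. Hence
$$|[x,y]|\le|x||y|,\qquad \big||x|-|y|\big|\le|x-y|,\qquad |gx|=|g||x|.$$

The support of $x$ is $\operatorname{supp}x=\{|x|>0\}$, a $\sigma$-finite set. The support of a subspace is the supremum of the supports of its vectors. A $\sigma$-finite set contained in the supremum of a family of sets is covered, up to a null set, by countably many of them.

For a unit vector $f\in K$, let $\nu_f=|f|^2\mu$. This is a probability measure. Let $X_p(f)$ be the closure of $A$ in $L^p(\nu_f)$. The map $g\mapsto gf$ extends to an isometry $L^2(\nu_f)\to K$ that carries $X_2(f)$ onto $\overline{Af}$. Since $A$ is an algebra, Hölder's inequality gives
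$$u\in X_{2k}(f)\quad\Longrightarrow\quad u^jf\in\overline{Af}\quad(0\le j\le k).\tag{1}$$

The first lemma replaces a sequence of vectors by one vector, at the cost of raising the exponent. For integers $m\ge2$ put
$$\gamma_m=\Gamma(1-1/m)^{m/(m+1)}.$$
Then $\gamma_2=\pi^{1/3}$, and $\gamma_m\to1$ as $m\to\infty$.

**Lemma 1.** *Let $M\subset K$ be a closed subspace, let $x_j\in M$ satisfy $\sum_j\|x_j\|^2=1$, and let $m\ge2$. There is a unit vector $f\in M$ such that*
$$\sum_j\|gx_j\|^2\le\gamma_m\|g\|^2_{L^{2m+2}(\nu_f)}\qquad(g\in N).$$
*In particular, $\operatorname{supp}x_j\subset\operatorname{supp}f$ for every $j$.*

*Proof.* Put $s=1/m$, $w=\sum_j|x_j|^2$ and $w_n=\sum_{j\le n}|x_j|^2$. For $f\in M$ let
$$J(f)=\int_{\{w>0\}}w^{1+s}|f|^{-2s}\,d\mu\in[0,\infty].$$
By Fatou's lemma, $J$ is lower semicontinuous.

Let $\xi_j$ be independent standard complex Gaussian variables. Thus $\mathbb E|\xi_j|^2=1$ and $\mathbb E|\xi_j|^{-2s}=\Gamma(1-s)$. The sums $f_n=\sum_{j\le n}\xi_jx_j$ converge in mean square to a random vector $f\in M$ with $\mathbb E\|f\|^2=1$.

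At a point where $w_n>0$, diagonalize the matrix $([x_i,x_j])_{i,j\le n}$. This shows that $|f_n|^2/w_n$ has the distribution of a convex combination of $|\xi_1|^2,\dots,|\xi_n|^2$. Convexity of $t\mapsto t^{-s}$ gives $\mathbb E|f_n|^{-2s}\le\Gamma(1-s)w_n^{-s}$. Therefore
$$\mathbb E\int_{\{w_n>0\}}w_n^{1+s}|f_n|^{-2s}\,d\mu\le\Gamma(1-s).$$
Along a subsequence, $f_n\to f$ almost surely, and then $|f_n|\to|f|$ in $L^2(\mu)$. Fatou's lemma, first for $\mu$ and then for the expectation, gives $\mathbb EJ(f)\le\Gamma(1-s)$. By Hölder's inequality,
$$\mathbb E\big[J(f)^{m/(m+1)}\|f\|^{2/(m+1)}\big]\le\gamma_m.$$

Choose an outcome for which $J(f)<\infty$ and the bracket is at most $\gamma_m$. Then $|f|>0$ almost everywhere on $\{w>0\}$, and in particular $f\ne0$. The bracket is unchanged by scaling $f$, so we may take $\|f\|=1$. Another application of Hölder's inequality gives
$$\int|g|^2w\,d\mu\le\Big(\int|g|^{2m+2}|f|^2d\mu\Big)^{1/(m+1)}J(f)^{m/(m+1)}.\qquad\square$$

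The second lemma is a second-order condition at a maximum.

**Lemma 2.** *Let $\nu$ be a probability measure and let $X\subset L^6(\nu)$ be a closed complex subspace. Let $Q(u)=\|Ru\|^2$, where $R$ is a bounded linear map from $X$ to a Hilbert space. Let $\Lambda:X\to\mathbb R$ be continuous and real-affine, and let $\delta>0$. There is a real-linear functional $\ell$ with $\|\ell\|<\delta$ such that*
$$F(u)=Q(u)-\|u\|_6^6+\Lambda(u)+\ell(u)$$
*attains its maximum on $X$. Every maximizer $u$ satisfies*
$$Q(c)\le9\int|u|^4|c|^2\,d\nu\qquad(c\in X).\tag{2}$$

*Proof.* We have $F(u)\to-\infty$ as $\|u\|_6\to\infty$, uniformly for $\|\ell\|\le1$. Existence therefore follows from (S), applied to a large ball.

Average the inequality $F(u+tc)\le F(u)$ over the circle $|t|=r$. The affine terms cancel. The mean of $Q(u+tc)$ is $Q(u)+r^2Q(c)$. The mean of $|u+tc|^6=|(u+tc)^3|^2$ is
$$|u|^6+9r^2|u|^4|c|^2+9r^4|u|^2|c|^4+r^6|c|^6.$$
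Subtract $F(u)$, divide by $r^2$ and let $r\to0$. $\square$

## 3. Domination by a single vector

**Lemma 3.** *Let $M\subset K$ be a closed $A$-invariant subspace. Let $w\in L^1(\mu)$ be nonnegative and supported in $\operatorname{supp}M$, and let $\varepsilon>0$. There are $v_j\in M$ such that*
$$\sum_j\|v_j\|^2\le\|w\|_1+\varepsilon,\qquad \int|a|^2w\,d\mu\le\sum_j\|av_j\|^2\quad(a\in A).$$

*Proof.* Restrict all functions to $\Sigma=\operatorname{supp}M$. Let $\mathcal C$ be the weak\*-closed convex cone in $L^\infty_{\mathbb R}(\Sigma)$ generated by $\{|a|^2:a\in A\}$. Its elements are nonnegative. It is closed under multiplication, because multiplication is separately weak\* continuous.

For $g\in\mathcal C$ put
$$\rho(g)=\sup\{\langle gx,x\rangle:x\in M,\ \|x\|\le1\}.$$
We claim that
$$g\le\rho(g)\quad\text{on }\Sigma.\tag{3}$$
Let $x\in M$. The inequality $\langle gg'x,x\rangle\le\rho(g)\langle g'x,x\rangle$ holds for $g'=|a|^2$, since $ax\in M$. It therefore holds for all $g'\in\mathcal C$. By induction, $\int g^n|x|^2d\mu\le\rho(g)^n\|x\|^2$ for every $n$. Thus $g\le\rho(g)$ on $\operatorname{supp}x$, which proves (3).

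Let $\mathcal D$ be the convex set of finite sums $\sum_j|v_j|^2$ with $v_j\in M$ and $\sum_j\|v_j\|^2\le\|w\|_1$. Let
$$\mathcal P=\Big\{p\in L^1_{\mathbb R}(\Sigma):\int|a|^2p\,d\mu\ge0\text{ for all }a\in A\Big\}.$$
Suppose that $w$ is not in the norm closure of $\mathcal D-\mathcal P$. Then some $g\in L^\infty_{\mathbb R}(\Sigma)$ satisfies
$$\int gw\,d\mu>\sup_{d\in\mathcal D,\ p\in\mathcal P}\int g(d-p)\,d\mu.$$
Since $\mathcal P$ is a cone, $\int gp\,d\mu\ge0$ for all $p\in\mathcal P$. The bipolar theorem gives $g\in\mathcal C$. Taking $p=0$ gives $\int gw\,d\mu>\rho(g)\|w\|_1$, contrary to (3).

Hence $w=d-p+r$ with $d\in\mathcal D$, $p\in\mathcal P$ and $\|r\|_1<\varepsilon/2$. It follows that
$$\int|a|^2w\,d\mu\le\int|a|^2d\,d\mu+\int|a|^2|r|\,d\mu\qquad(a\in A).$$
Repeat the argument for $|r|$, with a remainder of norm less than $\varepsilon/4$, and continue. The vectors collected at all stages have the required properties. $\square$

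Fix $\kappa=4.4$, and note that $\kappa>3\pi^{1/3}$.

**Proposition 4.** *Let $M\subset K$ be a closed $A$-invariant subspace. Let $x_j\in K$ be supported in $\operatorname{supp}M$, with $\sum_j\|x_j\|^2=1$. There is $z\in M$ such that*
$$\|z\|^2\le\kappa,\qquad\sum_j\|ax_j\|^2\le\|az\|^2\quad(a\in A).$$

*Proof.* Choose $\varepsilon>0$ such that $\lambda=(1+\varepsilon)\pi^{1/3}$ satisfies $3\lambda<\kappa$. Apply Lemma 3 to $w=\sum_j|x_j|^2$, obtaining vectors $v_j\in M$. Lemma 1 with $m=2$, after scaling, gives a unit vector $f\in M$ such that
$$\sum_j\|ax_j\|^2\le Q(a):=\sum_j\|av_j\|^2\le\lambda\|a\|^2_{L^6(\nu_f)}\qquad(a\in A).$$
Thus $a\mapsto(av_j)_j$ extends to a bounded map on $X_6(f)$, and $Q$ extends with it.

Apply Lemma 2 with $\Lambda=0$, and let $u$ be a maximizer. Put $z=3u^2f$. By (1), $z\in M$. By (2), $Q(a)\le\|az\|^2$ for all $a\in A$.

It remains to bound $\|z\|$. Differentiating $F(tu)$ in the real variable $t$ at $t=1$ gives
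$$6\|u\|_6^6=2Q(u)+\ell(u)\le2\lambda\|u\|_6^2+\delta\|u\|_6.$$
Hence $\limsup_{\delta\to0}\|u\|_6^4\le\lambda/3$. Since $\|z\|^2=9\|u\|_4^4\le9\|u\|_6^4$, we have $\|z\|^2\le\kappa$ when $\delta$ is small. $\square$

## 4. Invariant subspaces almost orthogonal to given vectors

We first split off the selfadjoint part of $W$. Let $\mathcal K$ be the set of functions
$$k=\sum_j[x_j,y_j],\qquad x_j\in H,\quad y_j\in K,\quad\sum_j(\|x_j\|^2+\|y_j\|^2)<\infty,$$
such that $\int ak\,d\mu=0$ for all $a\in A$. Let $e\in N$ be the supremum of the supports of the functions in $\mathcal K$.

**Lemma 5.** *We have $H=H_0\oplus H_1$, where $H_0=(1-e)H$ and $H_1=eH$ are $A$-invariant. The projections of $H$ onto $H_0$ and $H_1$ belong to $W$. Moreover, $H_0$ reduces $N$, and $W|_{H_0}=N|_{H_0}$.*

*Proof.* Let $g\in(1-e)N$. Every weak\*-continuous functional on $B(H,K)$ has the form $S\mapsto\sum_j\langle Sx_j,y_j\rangle$, with square-summable $x_j\in H$ and $y_j\in K$. If it annihilates $A|_H$, then $k=\sum_j[x_j,y_j]$ belongs to $\mathcal K$. Its value at $g|_H$ is then $\int gk\,d\mu=0$.

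Therefore $g|_H$ lies in the weak\* closure of $A|_H$ in $B(H,K)$. This closure is $W$, because $B(H)$ is weak\* closed in $B(H,K)$. In particular, $gH\subset H$.

Taking $g=1-e$ gives the decomposition and the projections. Letting $g$ vary shows that $H_0$ reduces $N$ and that $N|_{H_0}\subset W|_{H_0}$. The reverse inclusion holds because $N|_{H_0}$ is weak\* closed and contains $A|_{H_0}$. $\square$

**Proposition 6.** *Let $x_1,x_2\in H$, let $y_1,y_2\in eK$, and let $\varepsilon>0$. There is a closed $A$-invariant subspace $M\subset H$ such that*
$$\operatorname{supp}x_i\subset\operatorname{supp}M,\qquad\|P_My_i\|<\varepsilon\qquad(i=1,2).$$

*Proof.* We may assume that some $x_i$ is nonzero, since otherwise $M=\{0\}$ works.

**Step 1: choice of a measure.** Choose countably many $k_n=\sum_j[x_{nj},y_{nj}]\in\mathcal K$ such that $E=\bigcup_n\operatorname{supp}k_n$ contains the supports of $y_1$ and $y_2$. Choose $t_n>0$ so that the family consisting of $x_1$, $x_2$ and all $t_nx_{nj}$ is square summable. Normalize this family and apply Lemma 1 with $m=2$.

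We obtain a unit vector $f\in H$ with $\operatorname{supp}x_i\subset\operatorname{supp}f$. Write $\nu=\nu_f$. All $L^p$ norms in the rest of this proof refer to $\nu$. By Cauchy–Schwarz, there are constants $C_n$ with
$$\Big|\int gk_n\,d\mu\Big|=\Big|\sum_j\langle gx_{nj},y_{nj}\rangle\Big|\le C_n\|g\|_6\qquad(g\in N).$$
Hence $E\subset\operatorname{supp}f$, and $k_n=h_n|f|^2$ with $h_n\in L^{6/5}(\nu)$.

**Step 2: a density statement.** Let $\mathcal Y$ be the set of $h\in L^{6/5}(\nu)$ for which there is $q\in A$, nonzero $\nu$-almost everywhere, such that
$$\int aqh\,d\nu=0\qquad(a\in A).$$
Call such a $q$ a *witness* for $h$. Finitely many elements of $\mathcal Y$ have a common witness, namely the product of their witnesses. So $\mathcal Y$ is a linear space. It is invariant under $A$ and contains every $h_n$. We claim:
$$\text{every function in }L^{6/5}(\nu)\text{ supported in }E\text{ lies in the norm closure of }\mathcal Y.\tag{4}$$

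Let $h\in\mathcal Y$ have witness $q$, and let $b\in A$. Let $\Delta$ be a disc centred at $0$ with radius greater than $\|b\|$, and let $\sigma$ be area measure. Since $6/5<2$,
$$\int_\Delta\int\frac{|h|^{6/5}}{|b-\lambda|^{6/5}}\,d\nu\,d\sigma(\lambda)<\infty.\tag{5}$$
Also, $\nu\{b=\lambda\}=0$ for all but countably many $\lambda$. Thus $h/(b-\lambda)\in\mathcal Y$ for almost every $\lambda\in\Delta$, with witness $q(b-\lambda)$.

Suppose that $g\in L^6(\nu)$ annihilates $\mathcal Y$. We use the identity
$$\bar\zeta=\frac1\pi\int_\Delta\frac{d\sigma(\lambda)}{\zeta-\lambda}\qquad(\zeta\in\Delta).$$
Fubini's theorem applies by (5) and Hölder's inequality, and gives
$$\int g\bar bh\,d\nu=\frac1\pi\int_\Delta\int\frac{gh}{b-\lambda}\,d\nu\,d\sigma(\lambda)=0.$$
By Hahn–Banach, $\bar bh$ lies in the closure of $\mathcal Y$.

That closure is therefore invariant under the \*-algebra generated by $A$, which is weak\* dense in $N$. If $g$ annihilates $\mathcal Y$, it follows that $\int cgh_n\,d\nu=0$ for all $c\in N$ and all $n$. So $g=0$ on $E$. Hahn–Banach now gives (4).

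**Step 3: a perturbation of $f$.** The vectors $1_{\{|y_i|\le L|f|\}}y_i$ converge to $y_i$ as $L\to\infty$. We may therefore assume that $|y_i|\le L|f|$ for a fixed $L$. The functions $\phi_i=[f,y_i]/|f|^2$ are then bounded by $L$ and supported in $E$, and
$$\langle gf,y_i\rangle=\int g\phi_i\,d\nu\qquad(g\in L^2(\nu)).$$

Let $0<\delta\le1/12$. By (4), choose $\phi_1',\phi_2'\in\mathcal Y$, with a common witness $q$, such that $\sum_i\|\phi_i-\phi_i'\|_{6/5}^2\le\delta^4$. On $X_6(f)$ define
$$Q(c)=\|c\|_2^2+\delta^{-2}\sum_{i=1}^2\Big|\int c(\phi_i-\phi_i')\,d\nu\Big|^2.$$
Then $Q(c)\le\|c\|_2^2+\delta^2\|c\|_6^2$.

For $\zeta\in\mathbb C$ put
$$D(\zeta)=|\zeta|^6-1-6\operatorname{Re}(\zeta-1)=(|\zeta|^2-1)^2(|\zeta|^2+2)+3|\zeta-1|^2.$$
There is an absolute constant $c_0>0$ such that
$$D(\zeta)-|\zeta-1|^2\ge c_0|\zeta-1|^6.$$
Indeed, the quotient of the left side by $|\zeta-1|^6$ is positive and continuous for $\zeta\ne1$. It tends to $\infty$ as $\zeta\to1$ and to $1$ as $\zeta\to\infty$.

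The function $Q(u-1)-\int D(u)\,d\nu$ differs from $Q(u)-\|u\|_6^6$ by a continuous real-affine function. Lemma 2 therefore gives $\ell$ with $\|\ell\|<\delta$ and a maximizer $u\in X_6(f)$ of
$$Q(u-1)-\int D(u)\,d\nu+\ell(u-1).$$
This expression vanishes at the constant function $1$, so its maximum is nonnegative. Consequently,
$$c_0\|u-1\|_6^6\le\delta^2\|u-1\|_6^2+\delta\|u-1\|_6.$$
Thus $\|u-1\|_6\to0$ as $\delta\to0$.

Choose a scalar $\tau$ with $|\tau|\le\delta$ such that $\psi=u^2+\tau$ is nonzero $\nu$-almost everywhere. Then $\|\psi-1\|_2\to0$ as $\delta\to0$. By (2), for every $c\in A$,
$$\|c\psi\|_2\ge\|cu^2\|_2-\delta\|c\|_2\ge\big(\tfrac13-\delta\big)Q(c)^{1/2}\ge\tfrac14Q(c)^{1/2}.\tag{6}$$

**Step 4: the subspace.** Put $v=q\psi f$ and $M=\overline{Av}$. By (1), $v\in H$. Moreover, $\operatorname{supp}v=\operatorname{supp}f$, so the support condition holds.

Let $a\in A$ and put $c=aq$. Since $\int c\phi_i'\,d\nu=0$,
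$$\langle av,y_i\rangle=\int c\psi\phi_i\,d\nu=\int c(\psi-1)\phi_i\,d\nu+\int c(\phi_i-\phi_i')\,d\nu.$$
The definition of $Q$ and (6) give
$$|\langle av,y_i\rangle|\le(L\|\psi-1\|_2+\delta)\,Q(c)^{1/2}\le4(L\|\psi-1\|_2+\delta)\|av\|.$$
Hence $\|P_My_i\|\le4(L\|\psi-1\|_2+\delta)$. This is less than $\varepsilon$ when $\delta$ is small. $\square$

## 5. Proof of Theorem A

Fix $T\in B(H)$ and write $\beta=\beta(T)$. We begin with the graph-subspace estimate.

**Lemma 7.** *Let $Z\subset H$ be a closed $A$-invariant subspace. Let $V:Z\to H$ be a contraction with $Va=aV$ on $Z$ for all $a\in A$. If $z\in Z$ and $y\in H\ominus Z$, then*
$$|\langle TVz,y\rangle-\langle Tz,V^*y\rangle|\le2\beta\big(\|z\|^2+\tfrac12\|Vz\|^2\big)^{1/2}\|y\|.$$

*Proof.* Let $B=VP_Z\in B(H)$. For $|t|<1$ put
$$z_t=(I+tB)z,\qquad y_t=(I+\bar tB^*)^{-1}y.$$
For $a\in A$ we have
$$\langle az_t,y_t\rangle=\langle(I+tB)az,y_t\rangle=\langle az,y\rangle=0.$$
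So the holomorphic function
$$G(t)=\langle Tz_t,y_t\rangle=\langle(I+tB)^{-1}T(I+tB)z,y\rangle$$
satisfies $|G(t)|\le\beta\|z_t\|\|y_t\|$. Its derivative at the origin is
$$G'(0)=\langle TVz,y\rangle-\langle Tz,V^*y\rangle.$$

On the circle $|t|=r$, the mean of $\|z_t\|^2$ is $\|z\|^2+r^2\|Vz\|^2$. The mean of $\|y_t\|^2$ is $\sum_{n\ge0}r^{2n}\|B^{*n}y\|^2\le\|y\|^2/(1-r^2)$. Cauchy's formula and Cauchy–Schwarz give
$$r|G'(0)|\le\beta\,(\|z\|^2+r^2\|Vz\|^2)^{1/2}(1-r^2)^{-1/2}\|y\|.$$
Take $r^2=1/2$. $\square$

Put $C_0=2(2\kappa+\frac12)^{1/2}$, so that $C_0<6.1$. We next treat annihilating functionals of rank two.

**Lemma 8.** *Let $x_1,x_2,y_1,y_2\in H_1$ satisfy $\langle ax_1,y_1\rangle+\langle ax_2,y_2\rangle=0$ for all $a\in A$. Then*
$$|\langle Tx_1,y_1\rangle+\langle Tx_2,y_2\rangle|\le C_0\beta\,(\|x_1\|\|y_1\|+\|x_2\|\|y_2\|).$$

*Proof.* Replace any pair $(x_i,y_i)$ having a zero entry by $(0,0)$. Excluding the trivial case and rescaling, we may assume that $\|x_i\|=\|y_i\|$ and $\|x_1\|^2+\|x_2\|^2=1$.

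Given $\varepsilon>0$, take $M$ from Proposition 6. Proposition 4 gives $z\in M$ with $\|z\|^2\le\kappa$ and $\|ax_i\|\le\|az\|$ for all $a\in A$. Put $Z=\overline{Az}\subset M$. The maps $V_i(az)=ax_i$ extend to contractions $Z\to H$ that intertwine $A$.

The vector $V_1^*y_1+V_2^*y_2$ lies in $Z$. By hypothesis it is orthogonal to $Az$, so it is zero. Put $y_i'=y_i-P_My_i$. Then
$$y_i'\in H\ominus Z,\qquad\|y_i'\|\le\|y_i\|,\qquad\|y_i-y_i'\|<\varepsilon,\qquad\Big\|\sum_iV_i^*y_i'\Big\|\le2\varepsilon.$$
Lemma 7 and Cauchy–Schwarz give
$$\Big|\sum_i\langle Tx_i,y_i'\rangle-\Big\langle Tz,\sum_iV_i^*y_i'\Big\rangle\Big|\le2\beta\sum_i\big(\kappa+\tfrac12\|x_i\|^2\big)^{1/2}\|y_i\|\le C_0\beta.$$
Hence $|\sum_i\langle Tx_i,y_i\rangle|\le C_0\beta+2\varepsilon(1+\sqrt\kappa)\|T\|$. Let $\varepsilon\to0$. $\square$

An averaging argument now removes the restriction on the rank.

**Lemma 9.** *Let $(x_j)$ and $(y_j)$ be square-summable sequences in $H_1$ with $\sum_j\langle ax_j,y_j\rangle=0$ for all $a\in A$. Then*
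$$\Big|\sum_j\langle Tx_j,y_j\rangle\Big|\le19\beta\Big(\sum_j\|x_j\|^2\Big)^{1/2}\Big(\sum_j\|y_j\|^2\Big)^{1/2}.$$

*Proof.* Normalize both sums of squares to be $1$, and put $w=\sum_j|x_j|^2$. Proposition 4 with $M=H_1$ gives $z\in H_1$ with $\|z\|^2\le\kappa$ and $\int|a|^2w\,d\mu\le\|az\|^2$ for all $a\in A$. For all $i,j$,
$$|\langle ax_i,y_j\rangle|\le\int|a||x_i||y_j|\,d\mu\le\|az\|\Big(\int_{\{w>0\}}\frac{|x_i|^2|y_j|^2}{w}\,d\mu\Big)^{1/2}.$$
The Riesz representation theorem gives vectors $\eta_{ij}\in\overline{Az}$ with
$$\langle ax_i,y_j\rangle=\langle az,\eta_{ij}\rangle\quad(a\in A),\qquad\sum_{i,j}\|\eta_{ij}\|^2\le\sum_j\|y_j\|^2=1.$$

Put $d_n=\sum_{j\le n}\eta_{jj}$. By hypothesis,
$$|\langle az,d_n\rangle|=\Big|\sum_{j>n}\langle ax_j,y_j\rangle\Big|\le\|az\|\Big(\sum_{j>n}\|y_j\|^2\Big)^{1/2}.$$
Since $d_n\in\overline{Az}$, it follows that $\|d_n\|\to0$.

Let $\zeta_1,\dots,\zeta_n$ be independent and uniformly distributed on the unit circle. Define random vectors in $H_1$ by
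$$x=\sum_{i\le n}\zeta_ix_i,\qquad y=\sum_{j\le n}\zeta_jy_j,\qquad\eta=\sum_{i,j\le n}\bar\zeta_i\zeta_j\eta_{ij}.$$
For every outcome, $\langle ax,y\rangle=\langle az,\eta\rangle$ for all $a\in A$. By Lemma 8,
$$|\langle Tx,y\rangle-\langle Tz,\eta\rangle|\le C_0\beta(\|x\|\|y\|+\sqrt\kappa\,\|\eta\|).$$

The variables $\bar\zeta_i\zeta_j$ with $i\ne j$ are orthonormal and have mean zero. Therefore $\mathbb E\eta=d_n$ and $\mathbb E\|\eta\|^2\le1+\|d_n\|^2$. Also $\mathbb E(\|x\|\|y\|)\le1$. Taking expectations gives
$$\Big|\sum_{j\le n}\langle Tx_j,y_j\rangle-\langle Tz,d_n\rangle\Big|\le C_0\beta\Big(1+\sqrt{\kappa(1+\|d_n\|^2)}\Big).$$
Let $n\to\infty$, and note that $C_0(1+\sqrt\kappa)<6.1\cdot3.1<19$. $\square$

*Proof of Theorem A.* Since $W$ is weak\* closed, $\operatorname{dist}(T,W)$ is the supremum of $|\omega(T)|$ over the functionals
$$\omega(S)=\sum_j\langle Sx_j,y_j\rangle,\qquad x_j,y_j\in H,\quad\sum_j\|x_j\|^2\le1,\quad\sum_j\|y_j\|^2\le1,$$
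that annihilate $W$. Fix such an $\omega$.

For $i=0,1$, let $P_i\in W$ be the projection onto $H_i$. The functionals $\omega_i(S)=\omega(P_iSP_i)$ also annihilate $W$. Put
$$\alpha_i=\Big(\sum_j\|P_ix_j\|^2\Big)^{1/2}\Big(\sum_j\|P_iy_j\|^2\Big)^{1/2}.$$
By Cauchy–Schwarz, $\alpha_0+\alpha_1\le1$. Lemma 9 gives $|\omega_1(T)|\le19\alpha_1\beta$.

By Lemma 5, $W|_{H_0}$ is an abelian von Neumann algebra. Its invariant subspaces are invariant for $W$. So (R) gives
$$|\omega_0(T)|\le\alpha_0\operatorname{dist}(P_0T|_{H_0},W|_{H_0})\le2\alpha_0\beta.$$

Finally, both $P_0$ and $P_1$ belong to $\operatorname{Lat}W$, so
$$\|P_0TP_1+P_1TP_0\|=\max(\|P_0TP_1\|,\|P_1TP_0\|)\le\beta.$$
Adding the three estimates gives $|\omega(T)|\le20\beta$. $\square$

## 6. Proof of Theorem B

We combine Lemma 1 with the extremal argument of Brennan and Thomson. Assume $\varphi\ne0$, and fix $r$ with $\|\varphi\|<r<\|\varphi\|+\varepsilon$. The predual of $W$ is a quotient of the trace class. Hence
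$$\varphi(S)=\sum_j\langle Sx_j,y_j\rangle,\qquad\sum_j\|x_j\|^2=1,\qquad\sum_j\|y_j\|^2\le r^2,$$
for suitable $x_j,y_j\in H$.

Choose $m\ge2$ with $r\gamma_m^{1/2}\le\|\varphi\|+\varepsilon$, and put $p=2m+2$. Lemma 1 gives a unit vector $f\in H$ with
$$|\varphi(a|_H)|\le r\gamma_m^{1/2}\|a\|_{L^p(\nu_f)}\qquad(a\in A).$$
Thus $\varphi$ induces a functional on $X_p(f)$ whose norm $\lambda$ satisfies $0<\lambda\le\|\varphi\|+\varepsilon$. Since $X_p(f)$ is a reflexive Banach space, this functional takes the value $\lambda$ at some unit vector $u\in X_p(f)$.

Extend the functional to $L^p(\nu_f)$ with the same norm. By the equality case of Hölder's inequality, the extension is integration against $\lambda|u|^{p-2}\bar u$. Therefore
$$\varphi(a|_H)=\lambda\int a|u|^{2m}\bar u\,d\nu_f=\langle a\,u^mf,\ \lambda u^{m+1}f\rangle\qquad(a\in A).$$
By (1), the vectors $x=u^mf$ and $y=\lambda u^{m+1}f$ lie in $H$. They satisfy $\|x\|\le1$ and $\|y\|=\lambda$. The identity extends from $A|_H$ to $W$ by weak\* continuity. $\square$

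## 7. Consequences

**Corollary 10.** *The unital weakly closed algebra generated by each of the following is hyperreflexive with constant at most 20, and has property $\mathbb A_1(1)$:*

1. *a subnormal operator, or any jointly subnormal family;*
2. *the rational functions of a subnormal operator with poles off its spectrum;*
3. *any commuting family of isometries;*
4. *any spherical isometry, that is, a commuting tuple with $\sum_{i=1}^nS_i^*S_i=I$.*

*Proof.* Each family is jointly subnormal, so Theorems A and B apply. For (2), use the minimal normal extension, whose spectrum is contained in that of the operator. For (3), use the classical commuting unitary extension. For (4), joint subnormality is Athavale's theorem [1]. $\square$

In particular, the analytic Toeplitz algebras on the Hardy spaces of the polydisc and the ball are hyperreflexive, with a constant independent of the dimension. Kribs and Power mention the polydisc case as unresolved. Together with [15, Corollary 5.3], it shows that every single-vertex higher rank graph algebra is hyperreflexive.

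**Corollary 11.** *Every weak\*-closed linear subspace $\mathcal S\subset W$ satisfies*
$$\operatorname{dist}(T,\mathcal S)\le41\sup_{\|x\|\le1}\operatorname{dist}(Tx,\mathcal Sx)\qquad(T\in B(H)).$$

*Proof.* Suppose a weak\*-closed space is hyperreflexive with constant $C$ and has property $\mathbb A_1(1)$. By Kraus and Larson [14] and Davidson [7], each of its weak\*-closed subspaces is then hyperreflexive with constant at most $2C+1$. Apply this to $W$. $\square$

I do not claim that the constants 20 and 41 are optimal.
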